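\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem*{main}{Main Theorem}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}

\title[The biharmonic Dirichlet problem]{A Dimension-Free Range for the $L^p$ Biharmonic Dirichlet Problem on Lipschitz Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $L^p$ Dirichlet problem for the biharmonic equation is uniquely solvable for $2\le p\le 18/5$ on every bounded Lipschitz domain, in every dimension. The upper endpoint known previously tends to $2$ as the dimension $n$ grows, and solvability can fail for any $p>4$ when $n\ge5$. Our range is new for each $n\ge8$. The proof rests on an integral inequality whose weight is built from the least superharmonic majorant of a power of the solution. It also gives dimension-free higher integrability of biharmonic functions near the boundary of an arbitrary open set.
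\end{abstract}

\maketitle

\section{Introduction}

Given a bounded Lipschitz domain $\Omega\subset\R^n$ with outer unit normal $N$, the $L^p$ Dirichlet problem for $\Delta^2$ asks for a function $u$ such that
\begin{equation}\label{Dp}
\left\{
\begin{aligned}
&\Delta^2u=0\quad\text{in }\Omega,\\
&u=f\in L^p_1(\partial\Omega),\quad \frac{\partial u}{\partial N}=g\in L^p(\partial\Omega)\quad\text{on }\partial\Omega,\\
&(\nabla u)^*\in L^p(\partial\Omega).
\end{aligned}\right.
\end{equation}
Here $L^p_1$ is the first order Sobolev space, $(\cdot)^*$ is the nontangential maximal function, and the data are attained as nontangential limits almost everywhere.

Dahlberg, Kenig and Verchota \cite{DKV} solved \eqref{Dp} for $|p-2|<\e(\Omega)$, and showed that no $p<2$ works for all Lipschitz domains. Pipher and Verchota \cite{PV} obtained all $p\ge 2$ in dimensions two and three. They also observed that solvability can fail for any $p>6$ when $n=4$, and for any $p>4$ when $n\ge5$. Shen \cite{S1,S2} reached these bounds for $4\le n\le7$. For $n\ge8$ he proved in \cite{S3} that \eqref{Dp} is uniquely solvable if
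\begin{equation}\label{old}
2-\e<p<2+\frac4{n-\lambda_n}+\e,\qquad
\lambda_n=\frac{n+10+2\sqrt{2(n^2-n+2)}}7 .
\end{equation}
The same paper treats convex domains for $2-\e<p<\infty$. The convex case was completed to $1<p<\infty$ by Kilty and Shen \cite{KS}, using the Hessian bound of Mayboroda and Maz'ya \cite{MM}, and Zhuge \cite{Z} studied quasiconvex domains. For general Lipschitz domains and $n\ge8$, the range \eqref{old} is, as far as we know, still the best available. Its upper endpoint is $2+O(1/n)$.

Our aim is to show that the range of solvability does not shrink to the point $2$ in high dimensions. Write $T(Q,r)=B(Q,r)\cap\Omega$ and $I(Q,r)=B(Q,r)\cap\partial\Omega$, and put
\begin{equation}\label{qn}
q_8=88,\qquad q_n=\frac{6(n-4)}{n-8}\quad\text{for }n\ge9 .
\end{equation}
The main step is a local estimate that requires no regularity of the boundary.

\begin{theorem}\label{local}
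Let $n\ge8$. There is $\e_n>0$ such that the following holds for $q_n\le q<q_n+\e_n$. Let $\Omega\subset\R^n$ be any open set, $Q\in\R^n$ and $r>0$. Suppose that $\Delta^2v=0$ in $T(Q,4r)$ and that $\chi v\in W^{2,2}_0(T(Q,4r))$ for all $\chi\in C_0^\infty(B(Q,4r))$. Then there is $V\in W^{2,2}_0(T(Q,4r))$ such that $|V|\ge|v|^{q/2}$ a.e.\ in $T(Q,r)$ and
\begin{equation}\label{localest}
\int|\nabla^2V|^2\,dx\le C_{n,q}\,r^{n-4}\Big(\frac1{r^n}\int_{T(Q,2r)}|v|^2\,dx\Big)^{q/2}.
\end{equation}
\end{theorem}

By the Sobolev inequality, $v\in L^{6n/(n-8)}(T(Q,r))$ when $n\ge9$. In these dimensions $v$ need not be bounded, by a recent example of Li \cite{L}.

On a Lipschitz domain, Theorem \ref{local} can be interpolated with an $L^2$ estimate in boundary layers. This solves \eqref{Dp} for $2<p<4-2/(q-1)$.

\begin{main}
Let $\Omega$ be a bounded Lipschitz domain in $\R^n$, $n\ge8$, and set
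\begin{equation}\label{pn}
p_8=4-\frac2{87},\qquad p_n=\frac{18n-48}{5n-16}\quad\text{for }n\ge9 .
\end{equation}
There is $\e=\e(\Omega)>0$ such that \eqref{Dp} is uniquely solvable for $2-\e<p<p_n+\e$, with
\begin{equation}\label{Dpest}
\|(\nabla u)^*\|_{L^p(\partial\Omega)}\le C\big\{\|f\|_{L^p_1(\partial\Omega)}+\|g\|_{L^p(\partial\Omega)}\big\}.
\end{equation}
In particular this holds for $2\le p\le18/5$.
\end{main}

The exponent $p_n$ exceeds the endpoint of \eqref{old} for every $n\ge8$. Some values, truncated to two decimals, are as follows.
\[
\begin{array}{c|ccccc}
n&8&9&10&20&n\to\infty\\ \hline
2+4/(n-\lambda_n)&3.70&3.42&3.22&2.51&2\\
p_n&3.97&3.93&3.88&3.71&3.6
\end{array}
\]
By the duality theorem \cite[Theorem 1.1]{KS}, the $L^p$ regularity problem is uniquely solvable for $p_n/(p_n-1)\le p\le2$, hence for $18/13\le p\le2$ in all dimensions. We do not reach the natural endpoint $p=4$ for any $n\ge8$. The optimal endpoint lies in $(p_n,4]$, and we leave its value open.

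Let us describe the method. Following Maz'ya \cite{M}, the proof of \eqref{old} tests the equation against $u|x-Q|^{-\alpha}$. This controls the solution near one point at a time, and so allows the worst behavior to occur at too many points at once. The usual remedy for second order equations is the test function $|u|^{q-2}u$, but higher order operators are not $L^q$-dissipative for $q\ne2$ \cite{LM}. We use $F^{q-2}u$ instead, where a power of $F$ is the least superharmonic majorant of the same power of $|u|$. The Laplacian of this majorant is carried by the set where $u/F=\pm1$, and there the first and second derivatives of $u/F$ vanish almost everywhere. This removes enough terms for the rest to be written as a sum of nonnegative quantities.

We compute in the conformal metric defined by the majorant. Bochner's formula was applied to functions of this kind by Colding \cite{C} and, in such a metric, by Agostiniani and Mazzieri \cite{AM}. The layer estimate uses translations in the manner of Savar\'e \cite{Sa}. The passage from local estimates to \eqref{Dp} is Shen's real variable method \cite{S1,S2,S4}.

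\section{An Integral Inequality with a Superharmonic Weight}

In this section we prove the inequality behind Theorem \ref{local}. All functions are real valued. For $n\ge8$ and $0<\delta<(n-4)/2$ we write
\begin{equation}\label{param}
k=n-2,\qquad a=\frac{n-4}2,\qquad \gamma=a-\delta,\qquad b=a^2-\gamma^2,\qquad q=\frac{2a}\delta .
\end{equation}
Thus $k=2a+2$ and $n=2a+4$. Call $\delta$ \emph{admissible} if there are $s>0$, $m_1>0$ and $m_2\ge0$ such that $\theta:=(4+2s)/k<1$ and
\begin{align}
sk^2&=2bn+4m_1+2k(1-\theta)m_2,\label{c1}\\
s^2&<\theta b,\label{c2}\\
\theta m_1+(1-\theta)m_2&>2a^2-2a-2-3b,\label{c3}\\
\theta m_1^2+(1-\theta)m_2^2&<b(b+2k).\label{c4}
\end{align}

\begin{lemma}\label{adm}
The set of admissible $\delta$ is open and contains $(n-4)/q_n$.
\end{lemma}

\begin{proof}
Openness follows by fixing $s,m_2$ and solving \eqref{c1} for $m_1$.

For $n=8$ and $n=9$ take the values below, which satisfy \eqref{c1}.
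\[
\begin{array}{c|ccccc}
n&\delta&b&s&\theta&m_1=m_2\\ \hline
8&1/22&87/484&7/20&47/60&1961/1331\\
9&1/6&29/36&3/4&11/14&89/28
\end{array}
\]
Truncated to three decimals, \eqref{c2}--\eqref{c4} read $0.122<0.140$, $1.473>1.460$, $2.170<2.189$ for $n=8$. For $n=9$ they read $0.562<0.632$, $3.178>3.083$, $10.103<11.926$.

For $n\ge10$ we have $\delta=(n-8)/6\ge1/3$, and
\begin{gather*}
k=6(\delta+1),\qquad b=\delta(5\delta+4),\\
2a^2-2a-2-3b=3\delta^2+6\delta+2,\qquad b+2k=5\delta^2+16\delta+12 .
\end{gather*}
Take $m_1=3(\delta+1)(2\delta+1)$ and $m_2=0$, and define $s$ by \eqref{c1}. Then
\[
s=\frac{15\delta^3+38\delta^2+25\delta+3}{9(\delta+1)^2},\qquad
\theta=\frac{15\delta^3+56\delta^2+61\delta+21}{27(\delta+1)^3}<1 .
\]
Expanding gives
\begin{align*}
81(\delta+1)^4(\theta b-s^2)&=105\delta^5+413\delta^4+644\delta^3+446\delta^2+102\delta-9,\\
9(\delta+1)^2(\theta m_1-3\delta^2-6\delta-2)&=3\delta^4+19\delta^3+25\delta^2+13\delta+3,\\
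3(\delta+1)\big(b(b+2k)-\theta m_1^2\big)&=15\delta^5+91\delta^4+189\delta^3+132\delta^2-\delta-21 .
\end{align*}
All three are positive for $\delta\ge1/3$. For the last one, use $189\delta^3\ge7$ and $132\delta^2-\delta>14$.
\end{proof}

The weight comes from the classical obstacle problem (cf.\ \cite{LS}). We include a proof of what we need.

\begin{lemma}\label{obst}
Let $\psi\in C^{1,1}(\R^n)$ be nonnegative, compactly supported and not identically zero. There is a bounded, compactly supported function $\mu\ge0$ whose Newtonian potential $H=(-\Delta)^{-1}\mu$ satisfies $H\ge\psi$, and such that $\mu=0$ a.e.\ on $\{H>\psi\}$. Moreover $H>0$, and $H\in W^{2,t}_{\rm loc}(\R^n)$ for all $t<\infty$.
\end{lemma}

\begin{proof}
Let $h=\max(-\Delta\psi,0)$. By weak compactness in $L^2$, the convex functional $\frac12\int\mu\,(-\Delta)^{-1}\mu-\int\mu\psi$ has a minimizer subject to $0\le\mu\le h$. The first variation shows that $\mu=0$ a.e.\ on $\{H>\psi\}$ and $\mu=h$ a.e.\ on $\{H<\psi\}$. The latter set is open and bounded, and $H-\psi$ is superharmonic in it and vanishes on its boundary. Hence it is empty. In particular $\mu\not\equiv0$, so $H>0$. The regularity of $H$ follows from the Calder\'on--Zygmund estimate.
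\end{proof}

Fix a compactly supported $u\in C^{1,1}(\R^n)$, $u\not\equiv0$. Since $k/\delta>2$, Lemma \ref{obst} applies to $\psi=|u|^{k/\delta}$. Set
\begin{equation}\label{defs}
\begin{gathered}
M=\int\mu\,dx,\qquad \rho=H^{-1/k},\qquad \tau=\log\rho,\\
\phi=\rho^\delta u,\qquad V=\rho^{-\gamma}u=\rho^{-a}\phi .
\end{gathered}
\end{equation}
Then $|\phi|\le1$ and $V^2\ge|u|^q$.

We work in the metric $\hat g=\rho^{-2}dx^2$, with covariant derivative $D$ and volume element $d\omega=\rho^{-n}dx$. In this section $\dv$, traces, inner products and the norms of the following tensors refer to $\hat g$, while $\nabla$ and $\Delta$ remain Euclidean:
\[
z=D\tau,\quad E=|z|^2,\quad S=D^2\tau,\quad \kappa=\operatorname{tr}S,\qquad
\xi=D\phi,\quad X=D^2\phi,\quad L=\operatorname{tr}X .
\]
For any function $h$ one has $\Delta h=\rho^{-2}(\operatorname{tr}D^2h+k\langle z,Dh\rangle)$. Therefore
\begin{equation}\label{lap}
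\Delta(\rho^\nu\phi)=\rho^{\nu-2}\big\{L+(2\nu+k)\langle z,\xi\rangle+\nu(\nu+k)E\phi+\nu\kappa\phi\big\},\qquad \nu\in\R .
\end{equation}
The same computation for $H=\rho^{-k}$ gives $\mu=k\kappa\rho^{-n}$. Thus $\kappa\ge0$, and $\kappa=0$ a.e.\ on $\{|\phi|<1\}$. The first and second derivatives of $\phi$ vanish a.e.\ on any level set of $\phi$. Consequently
\begin{equation}\label{contact}
\kappa\,\xi=0,\qquad \kappa X=0,\qquad \kappa\phi^2=\kappa\qquad\text{a.e.}
\end{equation}

We will express everything through the following integrals, all taken over $\R^n$ with respect to $d\omega$:
\begin{gather*}
A_0=\int E^2\phi^2,\qquad A_1=\int E|\xi|^2,\qquad A_1'=\int\langle z,\xi\rangle^2,\qquad A_2=\int L^2,\\
J=\int\phi^2|S|^2,\qquad P_1=\int\kappa E,\qquad P_2=\int\kappa^2,\\
K=\int S(\xi,\xi),\qquad Y=2\int\phi\,S(z,\xi),\qquad Z=\int E\phi\langle z,\xi\rangle .
\end{gather*}
Those in the first two rows are nonnegative, and $A_1'\le A_1$.

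\begin{lemma}\label{ident}
With integrals taken with respect to $d\omega$,
\begin{align*}
\int L\langle z,\xi\rangle&=-K,&
\int|X|^2&=A_2-k(K+A_1-A_1'),\\
\int E\phi L&=-A_1-Y,&
\int\phi X(z,z)&=-A_1'-\tfrac12Y,\\
\int\phi\langle S,X\rangle&=-K-\tfrac k2Y,&
\int\phi^2S(z,z)&=-Z-\tfrac12P_1 .
\end{align*}
Furthermore, for a constant $c_n>0$,
\begin{equation}\label{W}
W:=Y-kZ=P_2+aP_1-J\ge c_nM^{2a/k}.
\end{equation}
\end{lemma}

\begin{proof}
Suppose for the moment that $H$ and $\phi$ are smooth, without assuming \eqref{contact}. As $e^{2\tau}\hat g$ is flat, the conformal transformation law for the Ricci tensor gives
\[
\Ric=k(S+E\hat g-z\otimes z)+\kappa\hat g .
\]
Put $\widetilde S=S-\kappa\hat g$. From $\dv S=D\kappa+\Ric(z)$ we get $\dv\widetilde S=kSz+\kappa z$. Also $DE=2Sz$. Hence
\begin{align*}
\dv\big(\langle z,\xi\rangle\xi-\tfrac12|\xi|^2z\big)&=L\langle z,\xi\rangle+S(\xi,\xi)-\tfrac12\kappa|\xi|^2,\\
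\dv(X\xi-L\xi)&=|X|^2-L^2+\Ric(\xi,\xi),\\
\dv(E\phi\,\xi)&=E\phi L+E|\xi|^2+2\phi S(z,\xi),\\
\dv(\phi\langle z,\xi\rangle z)&=\phi X(z,z)+\langle z,\xi\rangle^2+\phi S(z,\xi)+\kappa\phi\langle z,\xi\rangle,\\
\dv(\phi\widetilde S\xi)&=\phi\langle\widetilde S,X\rangle+\widetilde S(\xi,\xi)+k\phi S(z,\xi)+\kappa\phi\langle z,\xi\rangle,\\
\dv(\phi^2Ez)&=2\phi^2S(z,z)+2E\phi\langle z,\xi\rangle+\kappa E\phi^2 .
\end{align*}
For the field $\mathcal U=\widetilde Sz-\frac k2Ez$ we find in the same way
\begin{align}
\dv\mathcal U&=|S|^2-\kappa^2-a\kappa E,\label{U1}\\
\dv(\phi^2\mathcal U)&=\phi^2(|S|^2-\kappa^2-a\kappa E)+2\phi\widetilde S(z,\xi)-kE\phi\langle z,\xi\rangle .\label{U2}
\end{align}

Apart from \eqref{U1}, the right-hand sides are divergences of compactly supported fields, so they have integral zero. They contain no derivatives of $\tau$ or $\phi$ of order greater than two. By mollifying $H$ and $\phi$, which belong to $W^{2,t}_{\rm loc}$ for every finite $t$, we see that these integrals also vanish for the actual $H$ and $\phi$. Now \eqref{contact} gives the six identities, and \eqref{U2} gives the equality in \eqref{W}.

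Next integrate \eqref{U1} over a large ball. The same approximation applies, because a radial mollifier does not change $H$ near infinity. Define $\beta>0$ by $\beta^{-k}=M/(k|\mathbb S^{n-1}|)$. Then $\tau=\log(\beta|x|)+O(|x|^{-1})$ as $|x|\to\infty$, and this expansion may be differentiated. It follows that $|S|\to0$, that $E\to\beta^2$, and that the outer normal component of $z$ on $\{|x|=R\}$ tends to $\beta$. The $\hat g$-area of this sphere tends to $|\mathbb S^{n-1}|\beta^{1-n}$. Therefore
\[
\int|S|^2\,d\omega-P_2-aP_1=-\tfrac k2|\mathbb S^{n-1}|\beta^{4-n}=-c_nM^{2a/k}.
\]
Since $|\phi|\le1$, we have $J\le\int|S|^2d\omega$. This proves the inequality in \eqref{W}.
\end{proof}

We can now prove the weighted inequality.

\begin{theorem}\label{pos}
Let $\delta$ be admissible, and let $u\in C^{1,1}(\R^n)$ be compactly supported and not identically zero. In the notation \eqref{defs}, put
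\[
\cE^2=\int\Big\{|\Delta V|^2+|\nabla\tau|^2|\nabla V|^2+\big(|\nabla\tau|^4+|\Delta\tau|^2\big)V^2\Big\}\,dx .
\]
Then
\begin{equation}\label{posest}
\cE^2+M^{2a/k}\le C_{n,\delta}\int\Delta u\,\Delta(\rho^{-2\gamma}u)\,dx .
\end{equation}
\end{theorem}

\begin{proof}
Denote the last integral by $\cQ$. By \eqref{lap} with $\nu=-a\pm\gamma$, it is the integral with respect to $d\omega$ of the product of the two expressions
\[
L+(2\pm2\gamma)\langle z,\xi\rangle-(b+2a\mp2\gamma)E\phi-(a\mp\gamma)\kappa\phi .
\]
Multiplying out and using \eqref{contact} and Lemma \ref{ident}, we obtain
\begin{align*}
\cQ={}&A_2-4K+(2b+4a)(A_1+Y)+(4-4\gamma^2)A_1'-(4ak-4b)Z\\
&+b(b+2k)A_0+bnP_1+bP_2 .
\end{align*}

Take $s,m_1,m_2,\theta$ as in \eqref{c1}--\eqref{c4}, let $t=s/\theta$, and consider
\[
N_1=\int\big|X+\phi\,(m_1z\otimes z-tS)\big|^2d\omega,\qquad N_2=\int(L+m_2E\phi)^2d\omega .
\]
By Lemma \ref{ident},
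\begin{align*}
N_1={}&A_2-(k-2t)K-kA_1+(k-2m_1)A_1'+(tk-m_1)Y+2m_1tZ\\
&+m_1^2A_0+m_1tP_1+t^2J,\\
N_2={}&A_2-2m_2(A_1+Y)+m_2^2A_0 .
\end{align*}
In $\cQ-\theta N_1-(1-\theta)N_2$ the term $A_2$ cancels. So does $K$, because $\theta(k-2t)=4$. The coefficient of $Z$ is $-(4ak-4b+2sm_1)$, and that of $Y$ is
\[
\lambda=2b+4a+\theta m_1-sk+2(1-\theta)m_2 .
\]
Condition \eqref{c1} says that $k\lambda=4ak-4b+2sm_1$. Thus $Y$ and $Z$ together contribute $\lambda W$, and $\lambda>0$ since $b\le a^2$. Substituting $P_2=W-aP_1+J$, we arrive at
\begin{equation}\label{sos}
\begin{aligned}
\cQ={}&\theta N_1+(1-\theta)N_2+(\lambda+b)W+\Big(b-\frac{s^2}\theta\Big)J+\big(b(a+4)-sm_1\big)P_1\\
&+c_0A_0+c_1(A_1-A_1')+c_2A_1',
\end{aligned}
\end{equation}
where
\begin{align*}
c_0&=b(b+2k)-\theta m_1^2-(1-\theta)m_2^2,\\
c_1&=2b+4a+\theta k+2(1-\theta)m_2,\\
c_2&=2\big\{\theta m_1+(1-\theta)m_2-(2a^2-2a-2-3b)\big\}.
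\end{align*}
Every coefficient in \eqref{sos} is positive by \eqref{c2}--\eqref{c4}. For that of $P_1$, observe that
\[
(sm_1)^2<b\,\theta m_1^2<b^2(b+2k)\le b^2(a+2)^2 .
\]
In view of \eqref{W} and $A_2\le2N_2+2m_2^2A_0$, we conclude that
\[
A_0+A_1+A_2+J+M^{2a/k}\le C\cQ .
\]

It remains to return to Euclidean quantities. We have $|\nabla\tau|^2=\rho^{-2}E$, $\Delta\tau=\rho^{-2}(\kappa+kE)$, $\kappa^2\le n|S|^2$ and $|\nabla V|=\rho^{-a-1}|\xi-a\phi z|$. Together with \eqref{lap} for $\nu=-a$, these give $\cE^2\le C(A_0+A_1+A_2+J)$.
\end{proof}

\section{Boundary Estimates on Arbitrary Domains}

Here we localize Theorem \ref{pos} to prove Theorem \ref{local}. We first treat smooth solutions. Write $B_r=B(0,r)$.

\begin{lemma}\label{smooth}
Let $\delta$ be admissible and $q=2a/\delta$. Let $G$ be a bounded open set with smooth boundary. Suppose that $v\in C^\infty(\overline G)$, that $v=|\nabla v|=0$ on $\partial G$, and that $\Delta^2v=0$ in $G\cap B_3$. Then there is $V\in W_0^{2,2}(G)$ such that $|V|\ge|v|^{q/2}$ in $G\cap B_1$ and
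\[
\int|\nabla^2V|^2dx\le C_{n,\delta}\|v\|^q_{L^2(G\cap B_2)} .
\]
\end{lemma}

\begin{proof}
The extension of $v$ by zero lies in $C^{1,1}(\R^n)$. Fix a smooth $\eta$ with $0\le\eta\le1$, $\eta=1$ on $B_1$ and $\{\eta>0\}=B_2$. Put $u=\eta^kv$. If $u\equiv0$ we take $V=0$. Otherwise define $\rho,\tau,V,M,\cE,\cQ$ as in Section 2. The powers of $\rho$ lie in $W^{2,t}_{\rm loc}$ for all finite $t$, so multiplication by them preserves $W^{2,2}_0(G)$. Thus $V\in W_0^{2,2}(G)$, $V^2\ge|v|^q$ in $B_1$, and
\begin{equation}\label{test}
\int_{B_2}\Delta v\,\Delta(\eta^k\rho^{-2\gamma}u)\,dx=0 .
\end{equation}

For any function $h$,
\begin{equation}\label{conj}
\Delta(e^hV)\,\Delta(e^{-h}V)=\big(\Delta V+|\nabla h|^2V\big)^2-\big(2\nabla h\cdot\nabla V+V\Delta h\big)^2 .
\end{equation}
With $h=\gamma\tau$ this is the integrand of $\cQ$, and both brackets have $L^2$ norm at most $C\cE$. With $h=\gamma\tau-k\log\eta$ it is the integrand in \eqref{test}. Between these two choices each bracket changes by at most $C\mathcal R$, where
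\[
\mathcal R=\eta^{-1}\big(|\nabla V|+|\nabla\tau||V|\big)+\eta^{-2}|V| .
\]
Hence $\cQ\le C(\cE\|\mathcal R\|_2+\|\mathcal R\|_2^2)$, the norms being taken over $B_2$.

Let $U=\|\eta^{-2}V\|_2$. The Cauchy inequality gives $\int\eta^{-2}|\nabla\tau|^2V^2\le\cE U$. Since $V=O(\eta^k)$ and $\nabla V=O(\eta^{k-1})$ with $k\ge6$, we may also integrate by parts to get
\[
\int_{B_2}\eta^{-2}|\nabla V|^2=-\int_{B_2}\eta^{-2}V\Delta V+\frac12\int_{B_2}V^2\Delta(\eta^{-2})\le\cE U+CU^2 .
\]
So $\|\mathcal R\|_2^2\le C(\cE U+U^2)$. Theorem \ref{pos} and Young's inequality now yield
\begin{equation}\label{Lam}
\Lambda^q:=\cE^2+M^{2a/k}\le CU^2 .
\end{equation}

To bound $U$, let $F=\rho^{-\delta}\ge|u|$, so that $V^2=F^{q-2}u^2$. Since $H$ is the Newtonian potential of a measure of mass $M$,
\[
\int_{B_2}F^{k/\delta}dx=\int_{B_2}H\,dx\le CM\le C\Lambda^{k/\delta}.
\]
Note that $\eta^{-4}u^2=|u|^{2-4/k}|v|^{4/k}$ and $(qk-4)/(k-2)<qk/(k-2)=k/\delta$. By H\"older's inequality,
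\[
U^2\le\int_{B_2}F^{q-\frac4k}|v|^{\frac4k}
\le\|v\|_2^{\frac4k}\Big(\int_{B_2}F^{\frac{qk-4}{k-2}}\Big)^{\frac{k-2}k}
\le C\|v\|_2^{\frac4k}\Lambda^{q-\frac4k}.
\]
As $\Lambda$ is finite, this and \eqref{Lam} give $\Lambda\le C\|v\|_2$. Finally, $\int|\nabla^2V|^2=\int|\Delta V|^2\le\Lambda^q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
By Lemma \ref{adm} we can choose $\e_n$ so that $\delta=(n-4)/q$ is admissible. After a translation and a dilation, $Q=0$ and $r=1$. Exhaust $G=T(0,4)$ by an increasing sequence of open sets $G_j\Subset G$ with smooth boundaries. Fix $\chi\in C_0^\infty(B_4)$ equal to $1$ on $B_3$. Let $v_j$ be the orthogonal projection of $\chi v$ onto $W_0^{2,2}(G_j)$ for the inner product $\int\Delta h_1\,\Delta h_2$. Then $v_j\to\chi v$ in $W_0^{2,2}(G)$.

In $G_j$ we have $\Delta^2v_j=\Delta^2(\chi v)$. The right-hand side is smooth on $\overline{G_j}$ and vanishes in $B_3$. Thus $v_j\in C^\infty(\overline{G_j})$, and Lemma \ref{smooth} applies. The resulting functions $V_j$ are bounded in $W_0^{2,2}(G)$. Pass to a subsequence along which $V_j$ converges weakly and a.e., and $v_j$ converges a.e. The limit $V$ has the required properties.
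\end{proof}

\section{Boundary Estimates on Lipschitz Domains}

In this section we prove the Main Theorem. From now on $\Omega$ is a bounded Lipschitz domain, $d(x)=\operatorname{dist}(x,\partial\Omega)$, and $q\in(q_n,q_n+\e_n)$ is fixed. Since $p_n=4-2/(q_n-1)$,
\[
p_*:=4-\frac2{q-1}>p_n .
\]
It is convenient to use the maximal function
\[
\cN(h)(P)=\sup_{x\in\Omega}\Big(\frac{d(x)}{|x-P|}\Big)^n|h(x)|,\qquad P\in\partial\Omega .
\]
Clearly $(h)^*\le C\cN(h)$. Conversely, $(h)^*\ge|h(x)|$ on a surface ball of radius $c\,d(x)$ contained in $I(P,C|x-P|)$. Hence $\cN(h)$ is dominated by the Hardy--Littlewood maximal function of $(h)^*$, and $\|\cN(h)\|_2\le C\|(h)^*\|_2$. We abbreviate
\[
[h]_{p,Q,r}=\Big(\frac1{r^{n-1}}\int_{I(Q,r)}|h|^p\,d\sigma\Big)^{1/p}.
\]

\begin{lemma}\label{RH}
There are $K_0,r_0>0$, depending on $\Omega$, with the following property. Let $Q\in\partial\Omega$ and $0<r<r_0$. Suppose that $\Delta^2v=0$ in $\Omega$, $(\nabla v)^*\in L^2(\partial\Omega)$, and $v=\partial v/\partial N=0$ on $I(Q,K_0r)$. Then, for $2<p<p_*$,
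\[
[\cN(\nabla v)]_{p,Q,r/4}\le C_{p,\Omega}\,[\cN(\nabla v)]_{2,Q,K_0r}.
\]
\end{lemma}

\begin{proof}
Take $K_0$ large in terms of the Lipschitz character. Then take $r_0$ so small that, in suitable coordinates, $\Omega$ agrees in $B(Q,K_0r)$ with the region $\{x_n>\varphi(x')\}$ above a Lipschitz graph. Rescale so that $r=1$, and normalize $v$ so that $[\cN(\nabla v)]_{2,Q,K_0}=1$.

By the $L^2$ regularity theorem of \cite{V}, $\chi v\in W_0^{2,2}(\Omega)$ for every $\chi\in C_0^\infty(B(Q,K_0/2))$; see the proof of Theorem 2.27 in \cite{S3}. Integration along vertical segments gives $\|v\|_{L^2(T(Q,8))}\le C$. The boundary Caccioppoli inequality \cite[Lemma 2.1]{S3} then gives
\begin{equation}\label{norm}
\|v\|_{W^{2,2}(T(Q,4))}\le C .
\end{equation}

For $0<t\le1$ let $\Sigma_t=\{0<x_n-\varphi(x')<t\}$. If $h\in W^{2,2}(\R^n)$ vanishes below the graph, integration along vertical lines shows that
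\begin{equation}\label{strip}
\int_{\Sigma_t}h^2\,dx\le Ct^4\int_{\Sigma_t}|\nabla^2h|^2\,dx .
\end{equation}
Applied to the function $V$ of Theorem \ref{local}, this yields
\begin{equation}\label{Lq}
\int_{\Sigma_t\cap B(Q,1)}|v|^q\,dx\le Ct^4 .
\end{equation}

In $L^2$ one gains a power of $t$. Let $h=\chi v$, extended by zero, where $\chi\in C_0^\infty(B(Q,2))$ equals $1$ on $B(Q,1)$. For $\zeta\in W_0^{2,2}(T(Q,4))$ we have $\int\Delta v\,\Delta(\chi\zeta)=0$, so
\[
\int\Delta h\,\Delta\zeta=\int(2\nabla\chi\cdot\nabla v+v\Delta\chi)\Delta\zeta-\int(2\nabla\chi\cdot\nabla\zeta+\zeta\Delta\chi)\Delta v .
\]
After one integration by parts in the first term, \eqref{norm} bounds this by $C\|\zeta\|_{W^{1,2}}$. The translate $h_t(x)=h(x-te_n)$ belongs to $W_0^{2,2}(T(Q,4))$, and $\|\Delta h_t\|_2=\|\Delta h\|_2$. With $\zeta=h-h_t$ we obtain
\[
\int|\nabla^2\zeta|^2=\int|\Delta\zeta|^2=2\int\Delta h\,\Delta\zeta\le C\|h-h_t\|_{W^{1,2}}\le Ct .
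\]
Since $\zeta=h$ on $\Sigma_t$, \eqref{strip} gives
\begin{equation}\label{L2}
\int_{\Sigma_t\cap B(Q,1)}|v|^2\,dx\le Ct^5 .
\end{equation}

As $2<p<q$, H\"older's inequality, \eqref{Lq} and \eqref{L2} imply
\[
\int_{\Sigma_t\cap B(Q,1)}|v|^p\,dx\le Ct^{5-\frac{p-2}{q-2}} .
\]
In $T(Q,1)$ we have $d(x)\approx x_n-\varphi(x')$, and $v$ is bounded away from the boundary by interior estimates. Summing over dyadic layers, we get
\begin{equation}\label{solid}
\int_{T(Q,1)}\frac{|v|^p}{d^{\,p+1}}\,dx\le C\sum_{j\ge0}2^{-j\left(4-p-\frac{p-2}{q-2}\right)}\le C,
\end{equation}
because $(4-p)(q-2)>p-2$ is equivalent to $p<p_*$.

Finally, let $P\in I(Q,1/4)$. Split the supremum defining $\cN(\nabla v)(P)$ into the part $\cN_1(P)$ over $x\in T(Q,1/2)$ and the remaining part $\cN_2(P)$. If $|x-Q|\ge1/2$, then $|x-P|\approx|x-P'|$ for all $P'\in I(Q,1/4)$. Hence $\cN_2(P)\le C\inf_{I(Q,1/4)}\cN(\nabla v)\le C$. For the first part, the interior estimate
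\[
|\nabla v(x)|^p\le C\,d(x)^{-n-p}\int_{B(x,d(x)/2)}|v|^p\,dy
\]
shows that
\[
\cN_1(P)^p\le C\int_{T(Q,1)}\Big(\frac{d(y)}{|y-P|}\Big)^{np}\frac{|v(y)|^p}{d(y)^{n+p}}\,dy .
\]
The integral of $(d(y)/|y-P|)^{np}$ over $P\in I(Q,1/4)$ is at most $Cd(y)^{n-1}$. So \eqref{solid} gives $\int_{I(Q,1/4)}\cN_1^p\,d\sigma\le C$, which proves the lemma.
\end{proof}

We use Shen's real variable theorem in the following form. It results from \cite[Section 3]{S4} on covering $\partial\Omega$ by finitely many graph patches.

\begin{theorem}[Shen]\label{RV}
Let $2<p<p_0$, $K_1\ge1$ and $C_0,r_1>0$. Let $F\in L^2(\partial\Omega)$ and $G\in L^p(\partial\Omega)$. Suppose that for every $Q\in\partial\Omega$ and $0<r<r_1$ there are functions $F_1,F_2\ge0$ such that $|F|\le F_1+F_2$ on $I(Q,r)$ and
\[
[F_1]_{2,Q,r}\le C_0[G]_{2,Q,K_1r},\qquad
[F_2]_{p_0,Q,r}\le C_0\big\{[F]_{2,Q,K_1r}+[G]_{2,Q,K_1r}\big\}.
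\]
Then $\|F\|_p\le C\{\|F\|_2+\|G\|_p\}$, where $C$ depends only on $\Omega,p,p_0,K_1,C_0,r_1$.
\end{theorem}

\begin{proof}[Proof of the Main Theorem]
The range $2-\e<p\le2$ is contained in \cite{DKV}, and uniqueness for $p>2$ follows from uniqueness for $p=2$. Let $2<p<p_0<p_*$, $f\in L^p_1(\partial\Omega)$ and $g\in L^p(\partial\Omega)$. Let $u$ be the $L^2$ solution with these data. We apply Theorem \ref{RV} to $F=\cN(\nabla u)$ and $G=|\nabla_{\tan}f|+|g|$.

Fix $Q\in\partial\Omega$ and a small $r>0$. Choose $\chi\in C_0^\infty(B(Q,8K_0r))$ with $\chi=1$ on $B(Q,4K_0r)$ and $|\nabla\chi|\le C/r$. Let $c$ be the mean of $f$ over $I(Q,8K_0r)$, and let $u_1$ be the $L^2$ solution with data $(\chi(f-c),\chi g)$. Put
\[
v=u-c-u_1,\qquad F_1=\cN(\nabla u_1),\qquad F_2=\cN(\nabla v).
\]
Then $F\le F_1+F_2$ and $F_2\le F+F_1$. The $L^2$ estimate of \cite{DKV} and the Poincar\'e inequality give
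\[
\|F_1\|_{L^2(\partial\Omega)}\le C\|G\|_{L^2(I(Q,K_1r))}
\]
for some $K_1=K_1(\Omega)\ge8K_0$. The data of $v$ vanish on $I(Q,4K_0r)$. Lemma \ref{RH}, with $4r$ in place of $r$, therefore yields
\[
[F_2]_{p_0,Q,r}\le C[F_2]_{2,Q,4K_0r}\le C\big\{[F]_{2,Q,K_1r}+[G]_{2,Q,K_1r}\big\}.
\]
By Theorem \ref{RV}, $\|F\|_p\le C\{\|F\|_2+\|G\|_p\}$. One more use of the $L^2$ estimate gives \eqref{Dpest} for all $2<p<p_*$. Since $p_*>p_n>18/5$, the theorem follows.
\end{proof}

\begin{thebibliography}{DKV}

\bibitem[AM]{AM} V. Agostiniani and L. Mazzieri, \emph{Monotonicity formulas in potential theory}, Calc. Var. Partial Differential Equations \textbf{59} (2020), Paper No.~6.

\bibitem[C]{C} T. H. Colding, \emph{New monotonicity formulas for Ricci curvature and applications. I}, Acta Math. \textbf{209} (2012), 229--263.

\bibitem[DKV]{DKV} B. Dahlberg, C. Kenig and G. Verchota, \emph{The Dirichlet problem for the biharmonic equation in a Lipschitz domain}, Ann. Inst. Fourier (Grenoble) \textbf{36} (1986), 109--135.

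\bibitem[KS]{KS} J. Kilty and Z. Shen, \emph{A bilinear estimate for biharmonic functions in Lipschitz domains}, Math. Ann. \textbf{349} (2011), 367--394; arXiv:0906.0322.

\bibitem[LM]{LM} M. Langer and V. Maz'ya, \emph{On $L^p$-contractivity of semigroups generated by linear partial differential operators}, J. Funct. Anal. \textbf{164} (1999), 73--109.

\bibitem[LS]{LS} H. Lewy and G. Stampacchia, \emph{On the regularity of the solution of a variational inequality}, Comm. Pure Appl. Math. \textbf{22} (1969), 153--188.

\bibitem[L]{L} H. Li, \emph{Counterexamples for polyharmonic Dirichlet problems and $m$-harmonic capacity}, preprint (2026), arXiv:2611.39554.

\bibitem[MM]{MM} S. Mayboroda and V. Maz'ya, \emph{Boundedness of the Hessian of a biharmonic function in a convex domain}, Comm. Partial Differential Equations \textbf{33} (2008), 1439--1454.

\bibitem[M]{M} V. Maz'ya, \emph{Behaviour of solutions to the Dirichlet problem for the biharmonic operator at a boundary point}, Equadiff IV, Lecture Notes in Math. \textbf{703}, Springer, 1979, 250--262.

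\bibitem[PV]{PV} J. Pipher and G. Verchota, \emph{The Dirichlet problem in $L^p$ for the biharmonic equation on Lipschitz domains}, Amer. J. Math. \textbf{114} (1992), 923--972.

\bibitem[Sa]{Sa} G. Savar\'e, \emph{Regularity results for elliptic equations in Lipschitz domains}, J. Funct. Anal. \textbf{152} (1998), 176--201.

\bibitem[S1]{S1} Z. Shen, \emph{The $L^p$ Dirichlet problem for elliptic systems on Lipschitz domains}, Math. Res. Lett. \textbf{13} (2006), 143--159.

\bibitem[S2]{S2} Z. Shen, \emph{Necessary and sufficient conditions for the solvability of the $L^p$ Dirichlet problem on Lipschitz domains}, Math. Ann. \textbf{336} (2006), 697--725.

\bibitem[S3]{S3} Z. Shen, \emph{On estimates of biharmonic functions on Lipschitz and convex domains}, J. Geom. Anal. \textbf{16} (2006), 721--734; numbering as in arXiv:math/0510053.

\bibitem[S4]{S4} Z. Shen, \emph{The $L^p$ boundary value problems on Lipschitz domains}, Adv. Math. \textbf{216} (2007), 212--254.

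\bibitem[V]{V} G. Verchota, \emph{The Dirichlet problem for the polyharmonic equation in Lipschitz domains}, Indiana Univ. Math. J. \textbf{39} (1990), 671--702.

\bibitem[Z]{Z} J. Zhuge, \emph{Weak maximum principle for biharmonic equations in quasiconvex Lipschitz domains}, arXiv:1907.10857.

\end{thebibliography}

\end{document}
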